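\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\e}{\epsilon}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Compact curvature homogeneous manifolds]{Compact curvature homogeneous manifolds\\ with infinite dimensional moduli}
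\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the torus $T^n$, $n\ge4$, carries an infinite dimensional family of pairwise nonisometric metrics whose curvature tensor, together with its first $n-4$ covariant derivatives, is the same at all points and for all members of the family. We then build families of this kind, for any number of derivatives, on compact simply connected manifolds with positive Ricci curvature. This disproves Gromov's finiteness conjecture for curvature homogeneous metrics. It also shows that no fixed number of derivatives of the curvature tensor detects local homogeneity of Riemannian manifolds.
\end{abstract}
\maketitle

A Riemannian manifold $M^n$ is \emph{curvature homogeneous} if any two of its tangent spaces are related by a linear isometry that preserves the curvature tensor $R$. It is \emph{$k$-curvature homogeneous} if this isometry can be chosen to preserve $\nabla R,\dots,\nabla^kR$ as well. The isomorphism class of $(T_pM,g,R,\dots,\nabla^kR)$ is then called its \emph{$k$-model}. These notions go back to Singer \cite{si}, who showed that $k$-curvature homogeneity implies local homogeneity once $k$ is large in terms of $n$. We write $k(n)$ for the least such $k$.

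Curvature homogeneity alone is not enough. The first complete inhomogeneous examples are due to Takagi \cite{ta} and Sekigawa \cite{se}. Many more are now known, often depending on arbitrary functions; see \cite{tv,ktv,bkv,sw}. These flexible examples are noncompact. The compact inhomogeneous ones known to us come instead from the isoparametric hypersurfaces of Ferus, Karcher and M\"unzner \cite{fkm}. The contrast is the subject of the following conjecture, recorded in \cite{tv}; see also \cite{bkv}.

\begin{conj*}[Gromov]
On a compact manifold, the curvature homogeneous metrics with a given curvature tensor form, up to isometry, a finite dimensional space.
\end{conj*}

A second problem concerns the size of $k(n)$. An upper bound of about $3n/2$ is given in \cite{gr}, while $k(3)=k(4)=1$ by \cite{se,ssv}. For indefinite metrics there are inhomogeneous $k$-curvature homogeneous spaces for every $k$ \cite{gn}. For Riemannian metrics, Meusers \cite{me} found \emph{homogeneous} spaces with arbitrarily large Singer invariant. To our knowledge, however, it has remained open whether a $1$-curvature homogeneous Riemannian manifold must be locally homogeneous, even if no completeness is required; see \cite{gi}.

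\medskip

We settle both problems. By an \emph{infinite dimensional family} we mean a family of pairwise nonisometric metrics $g_v$, where $v$ ranges over an infinite dimensional convex set of functions and $g_v$ depends smoothly on $v$. For $\Phi\in\SL(n-1,\Z)$, let $M^n_\Phi$ be the $T^{n-1}$-bundle over the circle with monodromy $\Phi$, so that $M_I^n=T^n$.

\begin{main}\label{tori}
For each $n\ge4$ there is an $(n-4)$-model $\mathcal R_n$ such that every $M^n_\Phi$ carries an infinite dimensional family of $(n-4)$-curvature homogeneous metrics with model $\mathcal R_n$. None of them is locally homogeneous.
\end{main}

One might suspect that this flexibility comes from the fundamental group, or from the negative Ricci curvature present in these examples. Neither is needed.

\begin{main}\label{sc}
Given $k\ge0$ and $q$ sufficiently large, $\Sph^2\times\Spin(q)$ carries an infinite dimensional family of $k$-curvature homogeneous metrics with positive Ricci curvature and a common $k$-model. None of them is locally homogeneous.
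\end{main}

Together with the results in low dimensions quoted above, these theorems give:

\begin{cor*}
Gromov's conjecture is false in every dimension $n\ge4$, and it is false for simply connected manifolds. Furthermore, $k(n)\ge n-3$, and five is the lowest dimension of a $1$-curvature homogeneous Riemannian manifold that is not locally homogeneous.
\end{cor*}

The aim of realizing every linear gluing is taken from the work of Florit and Ziller \cite{fz} on geometric graph manifolds. Their building blocks meet along a flat torus, which has more local isometries than the blocks themselves. The product structure can therefore be turned across the torus without affecting the form of the curvature tensor, and they twist it so that a prescribed linear gluing becomes an isometry. In their setting the turn takes place along one hypersurface, where the curvature vanishes. In ours the curvature tensor is not allowed to change, and the turn takes place over an interval of hypersurfaces. Along each one we rotate infinitesimally by a motion that preserves a finite jet of the metric, but not the next one. The speed of rotation is an arbitrary function. In Theorem~\ref{tori}, finitely many of its parameters are spent on making $\Phi$ an isometry, and the rest are moduli. In Theorem~\ref{sc} the twist is inserted between two copies of $D^2\times\Spin(q)$, which play the part of the two solid tori of a lens space.

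\medskip

Section~\ref{prelim} collects the curvature formulas we need. We prove Theorem~\ref{tori} in Section~\ref{twist}, and Theorem~\ref{sc} in Section~\ref{simply}.

\section{Preliminaries}\label{prelim}

The tensors $R,\dots,\nabla^kR$ at a point depend only on the $(k+2)$-jet of the metric there. We will always verify curvature homogeneity through the following consequence of this fact.

\begin{lem}\label{jets}
Let $g_0$ be a homogeneous metric. Assume that at each point, in suitable coordinates, the $(k+2)$-jet of $g$ agrees with that of $g_0$. Then $g$ is $k$-curvature homogeneous, with the same $k$-model as $g_0$.
\end{lem}

Consider a metric $dt^2+\langle G(t)dx,dx\rangle$ on $\R^m\times\R$. The level sets of $t$ are flat, and their shape operator $\mathcal S=\nabla\partial_t=\frac12G^{-1}G'$ is parallel along each of them. If $\tr\mathcal S=0$, the Gauss, Codazzi and Riccati equations give
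\begin{equation}\label{ric}
\Ric(\partial_t)=-(\tr\mathcal S^2)\,\partial_t,\qquad
\Ric|_{\partial_t^\perp}=-\nabla_{\partial_t}\mathcal S .
\end{equation}

Next, let $\pi\colon P\to B$ be a principal bundle over a compact Riemannian manifold $(B,h)$, whose group is compact and simple and carries a bi-invariant metric. A connection form $\omega$ with curvature $F$ defines the \emph{connection metrics} $\pi^*h+\e^2|\omega|^2$. We identify sections of the adjoint bundle with invariant vertical vector fields, denote its covariant derivative by $D$, and write $\tilde X$ for the horizontal lift of $X$. The following facts are standard; see \cite[Chapter 9]{be}.

\begin{enumerate}
\item $\pi$ is a Riemannian submersion with totally geodesic fibers. The vertical part of $[\tilde X,\tilde Y]$ is $-F(X,Y)$, and $[\tilde X,s]=D_Xs$ for each section $s$ of the adjoint bundle.
\item The projection $x(t)$ of a unit speed geodesic has constant speed and satisfies $|\nabla_tx'|\le C\e|x'|$, where $C$ depends only on $\sup|F|$.
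\item If $\Ric_h>0$, then the connection metric has positive Ricci curvature for all small $\e$.
\end{enumerate}

\section{Twisting along flat tori and the proof of Theorem~\ref{tori}}\label{twist}

We first choose a homogeneous metric on $T^n$ and twist it. We then determine which twists close up.

\smallskip

Set $m=n-1\ge3$ and $E_{ij}=e_ie_j^\tp-e_je_i^\tp\in\so(m)$. For positive constants $\kappa_1,\dots,\kappa_{m-1}$, define
\[
S=e_1e_1^\tp-\tfrac1mI,\qquad
\Omega=\sum_{i=1}^{m-1}\kappa_iE_{i+1,i},\qquad
X=S+\Omega,\qquad Y=E_{m,m-1}.
\]
The next lemma is a form of Schwarz's normal form for stable matrices \cite{sch}.

\begin{lem}\label{model}
The constants can be chosen so that $e^{2\pi X}=I$ and $\kappa_1>1$.
\end{lem}

\begin{proof}
Take $X_0\in\so(m)$ with distinct eigenvalues $i\omega_1,\dots,i\omega_m$, where $\omega_j\in2\Z$, and let $c$ be a cyclic vector for $X_0$. Put $Z=X_0+\frac1mI$. The matrix
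\[
Q=\int_0^\infty e^{-sZ^\tp}cc^\tp e^{-sZ}\,ds
\]
is positive definite, and $Z^\tp Q+QZ=cc^\tp$. With respect to the inner product $Q$, the symmetric part of $Z$ is thus positive semidefinite of rank one. Its trace is $\tr Z=1$, so it is the orthogonal projection onto a unit vector $e_1$.

Let $\Omega$ be the skew-symmetric part of $Z$. The orthogonal complement of the span of the vectors $\Omega^je_1$ is $\Omega$-invariant, and $Z=\Omega$ on it. Since $Z$ has no imaginary eigenvalue, this complement is zero. Orthonormalizing $e_1,\Omega e_1,\dots,\Omega^{m-1}e_1$ puts $\Omega$ in the required form, with all $\kappa_i>0$. The resulting matrix $X$ is conjugate to $X_0$, and hence $e^{2\pi X}=I$. Finally,
\[
1-3\kappa_1^2=\tr Z^3=\frac1{m^2}-\frac3m\sum_j\omega_j^2,
\]
which gives $\kappa_1>1$ because $\sum_j\omega_j^2\ge4(m-1)$.
\end{proof}

We fix such constants and write $\kappa=\kappa_{m-1}$. For a smooth function $u\colon\R\to\R$, which we call the \emph{twist}, define $A_u\colon\R\to\SL(m,\R)$ and a metric $g_u$ on $\R^m\times\R$ by
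\begin{equation}\label{gu}
A_u'=(X+uY)A_u,\qquad A_u(0)=I,\qquad g_u=dt^2+|A_u(t)\,dx|^2.
\end{equation}
The untwisted metric $g_0$ is homogeneous, since it is preserved by the maps $(x,t)\mapsto(e^{-\tau X}x+b,\,t+\tau)$. It is a left invariant metric on a solvable group, as are the examples in \cite{me} and the models in \cite{ktv}. Let $\mathcal R_n$ be its $(n-4)$-model.

\begin{prop}\label{hom}
For every $u$, the metric $g_u$ is $(n-4)$-curvature homogeneous with model $\mathcal R_n$.
\end{prop}

\begin{proof}
Fix $t_0$ and set $C(t)=A_u(t)A_u(t_0)^{-1}$. In the coordinates $y=A_u(t_0)x$ the metric is $dt^2+\langle G(t)dy,dy\rangle$, where $G=C^\tp C$. We have $G(t_0)=I$ and $G'=2C^\tp SC$.

Let $\mathcal A_j$ be the algebra of matrices $aI+N$, where $N$ vanishes outside the upper left $j\times j$ block. Define constant matrices by $S_0=S$ and
\[
S_{j+1}=X^\tp S_j+S_jX=SS_j+S_jS+[S_j,\Omega].
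\]
Since $S\in\mathcal A_1$ and $\Omega$ is tridiagonal, induction gives $S_j\in\mathcal A_{j+1}$. Now $Y$ commutes with $\mathcal A_{m-2}$, so for $j\le m-3$ we obtain
\[
(C^\tp S_jC)'=C^\tp\big(S_{j+1}+u[S_j,Y]\big)C=C^\tp S_{j+1}C .
\]
Therefore $G^{(j+1)}(t_0)=2S_j$ for $0\le j\le m-2$. The jet of order $m-1=n-2$ of the metric thus depends on neither $u$ nor the point, and Lemma~\ref{jets} applies.
\end{proof}

The twist can nevertheless be read off from the metric.

\begin{prop}\label{inv}
An isometry between open subsets of $(\R^m\times\R,g_u)$ and $(\R^m\times\R,g_{\bar u})$ preserves $dt$, and pulls back the function $|\kappa+\bar u|$ to $|\kappa+u|$.
\end{prop}

\begin{proof}
The vector fields $V_i=A_u^{-1}e_i$ form an orthonormal frame of $\partial_t^\perp$, in which $\mathcal S$ has matrix $S$. From $\nabla_{\partial_t}V_i=[\partial_t,V_i]+\mathcal SV_i$ we get
\begin{equation}\label{frenet}
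\nabla_{\partial_t}V_i=-A_u^{-1}(\Omega+uY)e_i .
\end{equation}
In particular $\nabla_{\partial_t}V_1=-\kappa_1V_2$. By \eqref{ric}, the Ricci eigenvalues on $\partial_t^\perp$ are then $\kappa_1,-\kappa_1$ and $0$, while $\partial_t$ has eigenvalue $-(1-\frac1m)$. The latter is simple because $\kappa_1>1$. Hence an isometry sends $\partial_t$ to $\pm\partial_t$. The sign is positive, since $S$ and $-S$ have different eigenvalues for $m\ge3$.

The isometry therefore preserves $\mathcal S$, and so it preserves $V_1$ up to sign. Since $\kappa_1,\dots,\kappa_{m-2}$ are nonzero, \eqref{frenet} shows successively that it preserves $V_2,\dots,V_{m-1}$ up to sign. The claim follows from
\[
|\nabla_{\partial_t}V_{m-1}|^2=\kappa_{m-2}^2+(\kappa+u)^2. \qedhere
\]
\end{proof}

We now turn to the gluing. If $u$ has period $T$ and $A_u(T)=\Phi\in\SL(m,\Z)$, then $A_u(t+T)=A_u(t)\Phi$. In this case $g_u$ is invariant under the translations in $\Z^m$ and under $(x,t)\mapsto(\Phi^{-1}x,t+T)$, and it descends to $M_\Phi^n$.

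To solve $A_u(T)=\Phi$, write $A_u(t)=e^{tX}B_u(t)$. Then
\begin{equation}\label{B}
B_u'=u\,Y_tB_u,\qquad\text{where}\quad Y_t=e^{-tX}Ye^{tX}.
\end{equation}
By Lemma~\ref{model}, $Y_t$ is $2\pi$-periodic and $A_u(T)=B_u(T)$ for $T\in2\pi\Z$. We use a standard argument from control theory; compare \cite{js}.

\begin{lem}\label{gen}
The matrices $Y_t$, $t\in\R$, generate the Lie algebra $\fsl(m,\R)$.
\end{lem}

\begin{proof}
The algebra they generate contains $Y$ and is invariant under $\ad X$. It is thus a nonzero ideal of the algebra $\mathfrak g$ generated by $X$ and $Y$. Since $\fsl(m,\R)$ is simple, it suffices to show that $\mathfrak g=\fsl(m,\R)$.

Let $\mathfrak s_j\subset\so(m)$ be the algebra of rotations of the span of $e_j,\dots,e_m$. Then $\mathfrak s_{m-1}=\R Y\subset\mathfrak g$. Assume $\mathfrak s_j\subset\mathfrak g$ for some $2\le j\le m-1$. As $E_{mj}$ commutes with $S$,
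\[
[E_{mj},X]\equiv\kappa_{j-1}E_{m,j-1}\mod\mathfrak s_j ,
\]
and hence $\mathfrak s_{j-1}\subset\mathfrak g$. It follows that $\so(m)\subset\mathfrak g$, and then $S\in\mathfrak g$. This proves the claim, because $\so(m)$ acts irreducibly on the traceless symmetric matrices.
\end{proof}

\begin{prop}\label{close}
Let $\Phi\in\SL(m,\R)$. There exist $T\in2\pi\mathbb N$, a neighborhood $U$ of $I$ in $\SL(m,\R)$, and uniformly bounded functions $u_b\in C_c^\infty(2,T)$, depending smoothly on $b\in U$, such that $B_{u_b}(T)=\Phi b^{-1}$.
\end{prop}

\begin{proof}
Let $H$ be the group generated by all $\exp(\sigma Y_t)$. Consider the maps
\[
\Psi(s)=\exp(s_NY_{t_N})\cdots\exp(s_1Y_{t_1}),\qquad s\in\R^N,
\]
and let $V\subset\fsl(m,\R)$ be the image of $d\Psi_s$, right translated to the identity. Choose $N$, the $t_j$ and $s$ so that $\dim V$ is maximal. A further factor $\exp(\sigma Y_t)$ on the left replaces $V$ by $\R Y_t+\Ad(\exp\sigma Y_t)V$. By maximality, $\Ad(a)V$ contains every $Y_t$ for each $a\in H$. Thus $V$ contains the span of all $\Ad(a)Y_t$. This span is invariant under every $\ad Y_t$, so $V=\fsl(m,\R)$ by Lemma~\ref{gen}.

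In particular $H$ has interior points, and so $H=\SL(m,\R)$. After adding more factors, we may therefore assume that $\Psi$ takes the value $\Phi$ at a regular point. By periodicity, we may also assume that $2<t_1<\dots<t_N<T$ for some $T\in2\pi\mathbb N$.

Choose $\chi\in C^\infty_c(-1,1)$ with integral one, and for small $\delta>0$ set
\[
u^{s}(t)=\sum_j\frac{s_j}\delta\,\chi\Big(\frac{t-t_j}\delta\Big).
\]
Near $t_j$, the substitution $t=t_j+\delta\tau$ turns \eqref{B} into $dB/d\tau=s_j\chi(\tau)Y_{t_j+\delta\tau}B$, an equation that is smooth in $(s,\delta)$ up to $\delta=0$. Hence $s\mapsto B_{u^s}(T)$ converges to $\Psi$ in $C^1$ on compact sets as $\delta\to0$. For a fixed small $\delta$, this map also takes the value $\Phi$ at a regular point. A smooth local right inverse, evaluated at $\Phi b^{-1}$, provides $u_b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tori}]
Take $T$, $U$ and $u_b$ as in Proposition~\ref{close}, with $|u_b|\le C$. By \eqref{B} and Gronwall's inequality, there is $0<\eta<\kappa$ such that $B_w(2)\in U$ for all $w\in C_c^\infty(0,2)$ with $\|w\|_{L^1}<2\eta$. Fix a nonnegative $w_0\in C_c^\infty(0,1)$ with $\|w_0\|_{L^1}<\eta$, whose maximum exceeds $C+\eta$ and is attained at a single point $t_*$. For $v\in C_c^\infty(1,2)$ with $\sup|v|<\eta$, let $u(v)$ be the $T$-periodic extension of
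\[
w_0+v+u_b,\qquad\text{where}\quad b=B_{w_0+v}(2).
\]
Then $A_{u(v)}(T)=B_{u_b}(T)\,b=\Phi$, so $g_{u(v)}$ descends to $M^n_\Phi$. It has model $\mathcal R_n$ by Proposition~\ref{hom}. By Proposition~\ref{inv} it is not locally homogeneous, since $|\kappa+u(v)|$ is not constant.

Suppose that the metrics defined by $v$ and $\bar v$ are isometric. We lift the isometry to the universal covers. Proposition~\ref{inv} then shows that $|\kappa+u(v)|$ and $|\kappa+u(\bar v)|$ differ by a translation in $t$. Both attain their maximum exactly on $t_*+T\Z$, so they coincide. On $(1,2)$ this gives $v=\bar v$.
\end{proof}

\section{Simply connected examples with positive Ricci curvature}\label{simply}

Here the twist is applied to an immersion of $\Sph^2$ into a round sphere, along the parallels of $\Sph^2$. Pulling back the frame bundle of the target converts the extrinsic geometry of the immersion into intrinsic geometry. No closing condition arises, since the parallels are indexed by an interval.

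\smallskip

Fix $k$, and set $r=k+3$ and $J=r+1$. Let $W=\bigoplus_{j=1}^J(\R^3)^{\otimes j}$. For $q\ge\dim W$, regard $W$ as a subspace of $\R^{q+1}$ and choose a unit vector $e\perp W$. The map
\[
\varphi_0\colon\Sph^2\to\Sph^q,\qquad\varphi_0(p)=J^{-1/2}(p,\,p\otimes p,\dots,p^{\otimes J}),
\]
is an $\SO(3)$-equivariant embedding, so it induces a round metric $h$ on $\Sph^2$. Let $z(p)=\langle p,e_3\rangle$ be the height function, and let $L\subset W$ be the span of the vectors $e_3^{\otimes j}$. The component of $\varphi_0$ in $L$ is $\gamma\circ z$, where
\[
\gamma(z)=J^{-1/2}(z,z^2,\dots,z^J).
\]
For $z>0$ the vectors $\gamma,\gamma',\dots,\gamma^{(r)}$ form a basis of $L$, as their determinant is a nonzero multiple of $z^J$. Let $\nu(z)\in L$ be the unit vector orthogonal to $\gamma,\dots,\gamma^{(r-1)}$ for which $\lambda:=\langle\gamma^{(r)},\nu\rangle>0$.

Given $v\in C_c^\infty(\frac13,\frac23)$, define $O\colon[-1,1]\to\SO(q+1)$ and $\varphi_v\colon\Sph^2\to\Sph^q$ by
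\[
O'=v\,O\,(e\nu^\tp-\nu e^\tp),\qquad O(0)=I,\qquad\varphi_v(p)=O(z(p))\,\varphi_0(p),
\]
where $O'=0$ off the support of $v$. On each of the two polar caps, $\varphi_v$ is congruent to $\varphi_0$.

\begin{lem}\label{osc}
Let $p\in\Sph^2$ and $z_0=z(p)$. Modulo terms that vanish to order $r+2$ at $p$,
\[
O(z_0)^{-1}\varphi_v\equiv\varphi_0+(v\lambda)(z_0)\,\frac{(z-z_0)^{r+1}}{(r+1)!}\,e .
\]
In particular, $\varphi_v$ is an isometric immersion of $(\Sph^2,h)$.
\end{lem}

\begin{proof}
The matrices $O(z)$ are the identity on $(L\oplus\R e)^\perp$. Thus $\varphi_v$ is obtained from $\varphi_0$ by replacing $\gamma$ with $O\gamma$. By the choice of $\nu$, we have $O'\gamma^{(i)}=0$ for $i<r$ and $O'\gamma^{(r)}=v\lambda\,Oe$. Hence $(O\gamma)^{(i)}=O\gamma^{(i)}$ for $i\le r$, and $(O\gamma)^{(r+1)}=O(\gamma^{(r+1)}+v\lambda e)$. Taylor's formula completes the proof.
\end{proof}

Let $\omega$ be the Levi-Civita connection form on the spin frame bundle $\Spin(q+1)\to\Sph^q$. We denote by $P_v$ the pullback of this bundle by $\varphi_v$, endowed with the connection metric
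\[
\hat g_v=\pi^*h+\e^2|\omega|^2 .
\]
As $\Spin(q)$ is simply connected, $P_0$ is diffeomorphic to $\Sph^2\times\Spin(q)$. If $\tilde O$ is the lift of $O$ to $\Spin(q+1)$ with $\tilde O(0)=1$, then $(p,a)\mapsto(p,\tilde O(z(p))a)$ identifies $P_0$ with $P_v$. The $\hat g_v$ are thus a smooth family of metrics on a fixed manifold. The metric $\hat g_0$ is homogeneous under $\Spin(3)\times\Spin(q)$, by the equivariance of $\varphi_0$.

\begin{prop}\label{hom2}
Each $\hat g_v$ is $k$-curvature homogeneous, with the same $k$-model as $\hat g_0$.
\end{prop}

\begin{proof}
Composing $\varphi_v$ with a rotation of $\Sph^q$ does not change the isometry type of $P_v$. Given $p$, we may therefore assume by Lemma~\ref{osc} that $\varphi_v$ and $\varphi_0$ have the same $r$-jet at $p$. A local section $\sigma$ of the frame bundle near $\varphi_0(p)$ trivializes both pullbacks. The local connection forms $\varphi_v^*\sigma^*\omega$ and $\varphi_0^*\sigma^*\omega$ have the same jet of order $r-1=k+2$ at $p$. The same then holds for the two metrics along the fiber over $p$, and Lemma~\ref{jets} applies.
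\end{proof}

To distinguish these metrics, we first recover the fibration.

\begin{lem}\label{fib}
There is $\e_0>0$, independent of $v$ and $\bar v$, such that for $\e<\e_0$ every isometry $P_v\to P_{\bar v}$ takes fibers to fibers.
\end{lem}

\begin{proof}
Let $\ell$ be the length of a closed geodesic of $\Spin(q)$. At each point of $P_v$, the vertical closed geodesics of length $\e\ell$ span the vertical space, since the adjoint representation is irreducible. It suffices to show that every closed geodesic of this length is vertical.

The curvature $F$ is the pullback of that of $\Sph^q$ by an isometric immersion, so $|F|$ does not depend on $v$. Suppose that a closed geodesic of length $\e\ell$ is not vertical. By fact (2) in Section~\ref{prelim}, its projection is a regular closed curve in $(\Sph^2,h)$ of length at most $\e\ell$ and total absolute geodesic curvature at most $C\e^2\ell$. Realizing $(\Sph^2,h)$ as a sphere in $\R^3$, we obtain a closed space curve with total curvature $O(\e)$. For small $\e$ this contradicts Fenchel's theorem.
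\end{proof}

\begin{prop}\label{inv2}
For $\e<\e_0$, every isometry $P_v\to P_{\bar v}$ covers an isometry of $(\Sph^2,h)$ that pulls back $\mu_{\bar v}$ to $\mu_v$, where
\[
\mu_v=\big((v\lambda)^2\circ z\big)\,|dz|_h^{2r+2}.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{fib}, the isometry covers an isometry of the base and preserves horizontal lifts. Let $f=F(X_1,X_2)$, where $X_1,X_2$ is a local oriented orthonormal frame. Fact (1) in Section~\ref{prelim} expresses $f$ and its covariant derivatives in terms of brackets with horizontal lifts. The function $|D^rf|^2$ on $\Sph^2$ is therefore preserved, and it remains to compute it.

For an isometric immersion $\varphi$, the adjoint bundle is $\Lambda^2(\varphi^\perp)\subset\Lambda^2\R^{q+1}$, and we normalize the bi-invariant metric accordingly. The connection $D$ is differentiation followed by orthogonal projection, and $f=\pm\varphi_1\wedge\varphi_2$ with $\varphi_i=d\varphi(X_i)$. Thus $D^rf$ at $p$ depends on the $(r+1)$-jet of $\varphi$. Derivatives of order $r+1$ enter only when all $r$ derivatives fall on $\varphi_1$, or all on $\varphi_2$. By Lemma~\ref{osc}, the value of $D^rf$ at $p$ for $O(z_0)^{-1}\varphi_v$ differs from its value for $\varphi_0$ by
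\[
\pm(v\lambda)(z_0)\;dz^{\otimes r}\otimes\big(dz(X_1)\,e\wedge\varphi_2+dz(X_2)\,\varphi_1\wedge e\big).
\]
This tensor has squared norm $\mu_v(p)$. It is orthogonal to the tensor $D^rf$ of $\varphi_0$, which takes values in $\Lambda^2W$ and has constant norm by homogeneity. Hence $|D^rf|^2=c+\mu_v$, with a constant $c$ independent of $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sc}]
By fact (3) in Section~\ref{prelim}, we can fix $\e<\e_0$ such that $\hat g_0$ has positive Ricci curvature. Proposition~\ref{hom2} shows that all $\hat g_v$ share its $k$-model, and in particular they have positive Ricci curvature.

Let $v$ range over the nonzero nonnegative functions in $C_c^\infty(\frac13,\frac23)$. Since $\mu_v$ is not constant, Proposition~\ref{inv2} shows that $\hat g_v$ is not homogeneous. Being complete and simply connected, it is not locally homogeneous either \cite{si}.

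Finally, suppose that $\hat g_v$ and $\hat g_{\bar v}$ are isometric. The sets $\{\mu_v>0\}$ and $\{\mu_{\bar v}>0\}$ are nonempty unions of parallels in the northern hemisphere, so their centers of mass are positive multiples of $e_3$. The induced isometry of $\Sph^2$ therefore fixes $e_3$ and preserves $z$. Hence $\mu_v=\mu_{\bar v}$, and so $v=\bar v$.
\end{proof}

\begin{rems*}
$a)$ For $n=4$, the eigenvalues $0,\pm2i$ in Lemma~\ref{model} give $\kappa_1^2=80/27$ and $\kappa_2^2=37/27$. In a frame that is parallel along $\partial_t$, the axis $V_1$ of the shape operator traces a curve of constant speed on the unit sphere of $\R^3$. The curvature tensor records only this speed, while the twist prescribes the geodesic curvature of the curve.

\smallskip

$b)$ Gromov's conjecture also fails for real analytic metrics. The map $u\mapsto A_u(T)$ is smooth on $L^1(0,T)$, and we have seen that it takes the value $\Phi$ at a regular point. By density and the implicit function theorem, so does its restriction to the trigonometric polynomials of degree at most $d$, for all large $d$. This yields manifolds of analytic metrics on $M_\Phi^n$ of arbitrarily large dimension. By Proposition~\ref{inv}, each isometry class meets them in a subset of at most two circles.

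\smallskip

$c)$ We do not decide the conjecture in dimension three, where it concerns metrics with constant Ricci eigenvalues. Section~\ref{twist} does not apply there, since for $m=2$ no nonzero skew-symmetric matrix commutes with $S$.
\end{rems*}

\begin{thebibliography}{FKM}

\bibitem[Be]{be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[BKV]{bkv} E. Boeckx, O. Kowalski and L. Vanhecke, \emph{Riemannian manifolds of conullity two}, World Scientific, 1996.

\bibitem[FKM]{fkm} D. Ferus, H. Karcher and H. F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. 177 (1981).

\bibitem[FZ]{fz} L. Florit and W. Ziller, \emph{Geometric graph manifolds with non-negative scalar curvature}, arXiv:1705.04208.

\bibitem[Gi]{gi} P. Gilkey, \emph{The geometry of curvature homogeneous pseudo-Riemannian manifolds}, Imperial College Press, 2007.

\bibitem[GN]{gn} P. Gilkey and S. Nik\v cevi\'c, \emph{Complete $k$-curvature homogeneous pseudo-Riemannian manifolds}, Ann. Global Anal. Geom. 27 (2005).

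\bibitem[Gr]{gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[JS]{js} V. Jurdjevic and H. Sussmann, \emph{Control systems on Lie groups}, J. Differential Equations 12 (1972).

\bibitem[KTV]{ktv} O. Kowalski, F. Tricerri and L. Vanhecke, \emph{Curvature homogeneous spaces with a solvable Lie group as homogeneous model}, J. Math. Soc. Japan 44 (1992).

\bibitem[Me]{me} C. Meusers, \emph{High Singer invariant and equality of curvature}, Bull. Belg. Math. Soc. Simon Stevin 9 (2002).

\bibitem[SW]{sw} B. Schmidt and J. Wolfson, \emph{Complete curvature homogeneous metrics on $\SL_2(\R)$}, Pacific J. Math. 273 (2015).

\bibitem[Sc]{sch} H. R. Schwarz, \emph{Ein Verfahren zur Stabilit\"atsfrage bei Matrizen-Eigenwertproblemen}, Z. Angew. Math. Phys. 7 (1956).

\bibitem[Se]{se} K. Sekigawa, \emph{On some $3$-dimensional curvature homogeneous spaces}, Tensor (N.S.) 31 (1977).

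\bibitem[SSV]{ssv} K. Sekigawa, H. Suga and L. Vanhecke, \emph{Curvature homogeneity for four-dimensional manifolds}, J. Korean Math. Soc. 32 (1995).

\bibitem[Si]{si} I. M. Singer, \emph{Infinitesimally homogeneous spaces}, Comm. Pure Appl. Math. 13 (1960).

\bibitem[Ta]{ta} H. Takagi, \emph{On curvature homogeneity of Riemannian manifolds}, T\^ohoku Math. J. 26 (1974).

\bibitem[TV]{tv} F. Tricerri and L. Vanhecke, \emph{Curvature homogeneous Riemannian manifolds}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\end{thebibliography}

\end{document}
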